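\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\yh}{\hat{y}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title{Cluster monomials for $\operatorname{sl}(3)$ are the arborizable webs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $V=\C^3$, and let $R$ be the ring of polynomial $\SL(V)$-invariants of
$n\ge3$ vectors $v_1,\ldots,v_n$. As a vector space, $R$ is the sum of the
invariant spaces
$$\Inv(S^{d_1}V^*\otimes\cdots\otimes S^{d_n}V^*),$$
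and as a ring it is the homogeneous coordinate ring of $\Gr(3,n)$.
Kuperberg's non-elliptic webs \cite{Kup} form a basis of $R$. Khovanov and
Kuperberg \cite{KK} found that the web basis agrees with the dual canonical
basis in low degrees, but not in general.

The ring $R$ is also a cluster algebra \cite{Scott}, and its cluster
monomials are dual canonical \cite{KKKO,Qin}. They are defined by a recursion
which, for $n\ge10$, runs through infinitely many different quivers. Fomin and
Pylyavskyy \cite{FP} proposed a closed description of all of them in terms of
webs. It is based on the identity
\begin{equation}
(\tau\times x)\times(\tau\times z)=\det(\tau,x,z)\,\tau. \label{earb}
\end{equation}
Suppose that a tensor diagram contains a path $a,b,c$ with identical trees
$\tau$ hanging from $a$ and $c$, and let $x,y,z$ be the remaining edges at
$a,b,c$. An \emph{arborizing step} deletes $a,b,c$, joins $x$, $z$ and one
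copy of $\tau$ at a new vertex, and attaches the other copy to $y$. It
preserves the invariant, but usually not planarity. The result of applying
such steps for as long as possible does not depend on their order
\cite[Thm.~10.5]{FP}. We call a web \emph{arborizable} if the result is a
forest. The conjecture is that the cluster monomials are exactly the
arborizable basis webs \cite[Conj.~9.3, 10.6]{FP}. The evidence includes the
following:

\begin{description}
\item[1.] A planar tree is a cluster variable, and the powers of a web that
arborizes to a tree are again webs \cite{FP}.
\item[2.] The smallest counterexample of Khovanov and Kuperberg corresponds
to the square of the simplest web that is not a cluster variable \cite{FP}.
\item[3.] For $n=9$, where there are still only finitely many quivers, Fraser
\cite{Fraser} used a braid group action to show that the cluster variables
are arborizable webs.
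\end{description}

We prove both directions of the conjecture for every $n$. Write $[D]$ for the
invariant of a diagram $D$.

\begin{theorem} Every cluster monomial of $R$ is, up to sign, a basis web.
For a basis web $W$ in $R$, the following are equivalent:
\begin{description}
\item[(a)] $\pm[W]$ is a cluster monomial.
\item[(b)] $W$ is arborizable.
\item[(c)] For every $m$ and every $m$-fold covering graph $D$ of $W$, the
invariant $[D]$ is a scalar multiple of $[W]^m$.
\end{description}
In particular, the cluster variables of $R$, including the frozen ones, are
the indecomposable basis webs that arborize to trees. \label{thmain}
\end{theorem}

Thus one can decide whether a web is a cluster monomial without mutating at
all, in fewer steps than the web has vertices. It also follows that every
arborizable web is dual canonical at $q=1$.

That (b) implies (c) is immediate, because an arborizing step lifts to any
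cover and all covers of a forest are trivial. In Sections~\ref{scross}
and~\ref{stight} we show that cluster monomials are webs which satisfy (c). In
Sections~\ref{sstate} and~\ref{sforest} we deduce (b) from (c). To deduce (a)
from (b) we must produce a sequence of mutations that reaches a given web. We
do this in Sections~\ref{splans} and~\ref{sreach}, by showing that any planar
ruler construction can be followed by mutations.

Several ideas come from elsewhere. The crossing number of
Section~\ref{scross} is due to Shen, Sun and Weng \cite{SSW}, and the
induction in Section~\ref{stight} is modelled on Qin's treatment of
triangular bases \cite{Qin}. Section~\ref{sstate} combines a discrete form of
the spectral networks of Gaiotto, Moore and Neitzke \cite{GMN,Neitzke} with
the loop series of Chertkov and Chernyak \cite{CC}. The plans of
Section~\ref{splans} are relatives of the weaves of Casals and Zaslow
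\cite{CZ}.

\section{Webs and clusters}

It is convenient to begin with a larger ring. Mark $n$ points
counterclockwise on the boundary of a disk. Give the point $i$ a vector $v_i$
and a covector $l_i$ with $\pair{l_i}{v_i}=0$. Let $A\supset R$ be the ring of
invariants of these data, graded by the degrees in the $2n$ arguments.

A \emph{diagram} is an oriented graph whose vertices are marked points,
trivalent sources and trivalent sinks. An edge at a marked point $i$ is a
\emph{leg}. It carries $v_i$ if it leaves $i$, and $l_i$ if it enters $i$.
Putting a determinant at each trivalent vertex defines $[D]\in A$ up to a
sign, which will not matter. When we speak of cycles, components or covers,
the legs at a marked point are detached from each other but keep their labels.

A \emph{web} is a diagram embedded in the disk. A face is \emph{pinched} if it
meets the boundary only at one marked point. A \emph{basis web} has no closed
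loops, no interior faces with fewer than six sides, and no pinched faces with
fewer than four. We ignore the order of parallel arcs. The basis webs form a
basis of $A$, and those without covector legs form a basis of $R$
\cite{Kup,FP,IY}. Any drawn diagram can be expanded in this basis by the
following rules, each of which holds up to signs. A crossing is the sum of its
oriented smoothing and an H. A closed component is an integer. An interior
bigon is twice an edge, and an interior square is the sum of its two
smoothings. A pinched face with one or two sides gives zero, and the H that
bounds a pinched triangle can be removed.

A cluster $T=(x_1,\ldots,x_N)$ will always include the frozen variables. We
write $X^a$ for a Laurent monomial in $T$, and $\supp f$ for the set of
exponents that occur in $f$. The exchange relation at a mutable index $k$ is
$x_kx_k'=X^{[b_k]_+}+X^{[-b_k]_+}$, and we put $\yh_k=X^{b_k}$ \cite{FZ}. An
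element is \emph{pointed} at $g$ if it is $\pm X^g$ times a polynomial in the
$\yh_k$ with constant term 1. Cluster variables are pointed \cite{DWZ}. They
are also irreducible and pairwise non-associate \cite{GLS}.

Each triangulation of the $n$-gon gives a cluster of $A$ \cite{FG,IY}. It
consists of $\pair{l_i}{v_k}$ for each oriented edge, frozen if the edge is a
side, and $[ijk]=\det(v_i,v_j,v_k)$ for each triangle. For a counterclockwise
triangle $ijk$, and for the variable $\pair{l_i}{v_k}$ in a counterclockwise
quadrilateral $ijkm$, we have respectively
\begin{equation}
\yh=\frac{\pair{l_i}{v_j}\pair{l_j}{v_k}\pair{l_k}{v_i}}
{\pair{l_j}{v_i}\pair{l_k}{v_j}\pair{l_i}{v_k}},\qquad
\yh=\frac{\pair{l_i}{v_m}[ijk]}{\pair{l_i}{v_j}[ikm]}. \label{eyhat}
\end{equation}
These seeds are mutation equivalent. Every arc and every tripod, of either
orientation, is a cluster variable, and the cluster algebra is $A$ by the
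criterion of \cite[Prop.~3.6]{FP}. There are $3n-8$ mutable variables and $2n$
frozen ones, and their degrees span a lattice of rank $2n$.

Start with the fan triangulation at the point 1, and mutate at
$\pair{l_j}{v_1}$ and $\pair{l_1}{v_j}$ for $j=3,\ldots,n-1$. The resulting
cluster contains the determinants $[1,j,j+1]$, $[1,2,j]$ and $[j-1,j,j+1]$.
With the cyclically consecutive ones frozen, they form a standard seed of $R$.
Thus every cluster monomial of $R$ is one of $A$.

\section{Crossing numbers} \label{scross}

Draw diagrams $D$ and $E$ in general position, with the marked points of $E$
turned half a step counterclockwise. A crossing of $D$ with $E$ is
\emph{heavy} if $E$ passes from the right of $D$ to its left, and
\emph{light} otherwise. These cost $2/3$ and $1/3$ respectively, and
$\cost(D,E)$ is the total. Modulo 1, the cost is a bilinear function of the
degrees of $D$ and $E$, because diagrams are relative cycles modulo 3.

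For basis webs $W$ and $E$, let $J(W,E)$ be the least cost of two planar
drawings. For $f\in A$, let $J(f,E)$ be the largest $J(W,E)$ over the webs $W$
that occur in $f$, and define $J(E,f)$ likewise. Let $\sigma$ turn a web one
step counterclockwise and reverse its edges, and let a bar denote a reflection
of the disk. Then
\begin{equation}
J(\sigma E,W)=J(W,E)=J(\overline{E},\overline{W}). \label{esym}
\end{equation}

We need one property of minimal cut paths \cite{Kup,KK}. Let $P$ and $Q$ be
boundary points of a disk that contains a non-elliptic web. Take a path from
$P$ to $Q$ with as few crossings as possible, say $a$ heavy and $b$ light.
Then its weight
$$\pi(P,Q)=\tfrac13(2a+b,\;b-a,\;-a-2b)$$
does not depend on the path. Moving $Q$ past an endpoint of the web adds a
weight of $V$ or of $V^*$, according to whether the crossing is heavy or
light. So each coordinate of $\pi$ increases by at most the cost of the move.

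\begin{lemma} If $E$ is a basis web and $D$ is any drawn diagram, then
$J([D],E)\le\cost(D,E)$. In particular, $J(ff',E)\le J(f,E)+J(f',E)$. The same
holds with the arguments exchanged. \label{lcost}
\end{lemma}
\begin{proof} We check that the expansion rules can be applied without raising
the cost. A crossing of $D$ is resolved away from $E$. For a bigon, we keep
the cheaper edge and reverse it, which at most doubles its cost.

Consider a square $abcd$ with sources $a$ and $c$, and write $|ab|$ for the
cost of an edge. The part of $E$ inside the square is non-elliptic. One
smoothing consists of strands from $b$ to $a$ and from $d$ to $c$, which we
draw as minimal cut paths. They can be made disjoint, since the two sides of a
bigon between them would have equally many crossings and could be exchanged.
The first strand costs
$$\pi_1(a,b)+\pi_2(a,b)\le |ab|+\pi_2(a,c)+|cb|,$$
and the second costs at most $|cd|+\pi_2(c,a)+|ad|$. Since
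$\pi_2(c,a)=-\pi_2(a,c)$, the sum is at most the cost of the square. The other
smoothing is symmetric.

Removing the H of a pinched triangle is the same operation on a square with
one side of length zero. Exchanging two adjacent, oppositely oriented parallel
arcs is the case of two sides of length zero, so $J$ does not depend on the
order of such arcs. The last assertion follows by reflection.
\end{proof}

Multiplying a basis web by a frozen variable $P$ only adds a disjoint arc, so
$J(WP,E)=J(W,E)+J(P,E)$. We use this formula to allow negative powers of
frozen variables in the first argument.

\begin{lemma} Suppose that the monomials $X^c$, $c\ge0$, of some cluster are
basis webs, and that $J(X^c,E)=\lambda(c)$ is linear in $c$. Then
$J(f,E)\ge\max_{\supp f}\lambda$ for all $f\ne0$. \label{llower}
\end{lemma}
\begin{proof} For large $c$, the Laurent expansion of $fX^c$ is its expansion
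in webs. Hence
$\max_{\supp f}\lambda+\lambda(c)=J(fX^c,E)\le J(f,E)+\lambda(c)$.
\end{proof}

\section{From clusters to covers} \label{stight}

Call a cluster $T$ of $A$ \emph{tight} if there is a bilinear form $L$ with
\begin{equation}
L(b_k,c)=-c_k,\qquad L(c,b_k)=c_k \label{eform}
\end{equation}
for all mutable $k$, such that the following hold for all $a\ge0$:
\begin{description}
\item[T1.] The monomial $X^a$ is a basis web, up to sign.
\item[T2.] The basis webs $W$ are pointed at distinct exponents $g(W)$, and
$J(W,X^a)=L(g(W),a)$.
\item[T3.] The same is true with each $\yh_k$ inverted and with the arguments
of $J$ and of $L$ exchanged.
\end{description}
For a tight cluster,
\begin{equation}
J(f,X^a)=\max_{c\in\supp f}L(c,a),\qquad
J(X^a,f)=\max_{c\in\supp f}L(a,c). \label{etight}
\end{equation}
Indeed, among the webs in $f$ that attain $J(f,X^a)$, take one whose exponent
$g(W)$ is minimal for the order generated by the $b_k$. Then $X^{g(W)}$ cannot
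cancel.

Equation~(\ref{eform}) makes the $b_k$ independent. By counting dimensions,
every exponent $c$ of degree zero is then a rational combination
$\sum n_kb_k$, with $n_k=-L(c,e_k)=L(e_k,c)$.

Put $y_j=\sigma x_j$. In a tight cluster, (\ref{esym}) gives
\begin{equation}
L(g(y_j),c)=L(c,e_j). \label{edual}
\end{equation}
Taking $c=b_k$, we see that the mutable part of $g(y_j)$ is $-e_j$ when $j$ is
mutable. So for each $g\in\Z^N$ there is an element $Z_g$ pointed at $g$ which
is the product of the $x_j^{[g_j]_+}y_j^{[-g_j]_+}$, over mutable $j$, and a
Laurent monomial in the frozen variables.

\begin{proposition} The cluster of a triangulation is tight.
\end{proposition}
\begin{proof} A monomial in this cluster is the basis web that has parallel
arcs along the edges and a honeycomb in each triangle \cite{Kup,IY}. This is
T1. We put $L(e_i,e_j)=J(x_i,x_j)$.

Color the edges of two diagrams with three colors, distinct at each trivalent
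vertex. Give a crossing of colors $c$ and $c'$ the weight
$\pm(\delta_{cc'}-1/3)$, with the plus sign if it is heavy. The total weight
is at most the cost. It depends only on the colors of the legs, since it is an
intersection number of cycles with coefficients in the weight lattice.

Let $u$ be a colored arc or tripod, turned half a step, and let $F_i$ be its
face that contains the point $i$. Let $h_c(F)$ be the total weight of a path
of color $c$ from a fixed face to $F$. The cheapest path from $F$ to $F'$
costs $d(F,F')=\max_c(h_c(F')-h_c(F))$. Give the $c$th coordinates of $l_i$
and $v_i$ the degrees $h_c(F_i)$ and $-h_c(F_i)$. For any arc or tripod $y$,
\begin{equation}
J(y,u)=\deg_u y, \label{eflat}
\end{equation}
and the right side is the largest total weight of a coloring of $y$. For an
arc from $j$ to $i$, both sides are $d(F_j,F_i)$. For a tripod they are 0, the
cost of the odd leg, or 1, according to whether its ends lie in one, two or
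three faces. A honeycomb can be colored like a tripod, with one color on each
side. Applying the lower bound to each pair of components, and
Lemma~\ref{lcost} for the upper bound, we obtain $J(X^a,X^c)=L(a,c)$.

Next we check the first equation in (\ref{eform}) against each variable $u$ of
the cluster. The second follows by reflection. If $u=[abc]$, its faces divide
the marked points into the blocks $(a,b]$, $(b,c]$, $(c,a]$, and passing to
the next block costs $2/3$. If $u=\pair{l_b}{v_a}$, the blocks are $(b,a]$ and
$(a,b]$, and passing from the first to the second costs $2/3$. The first ratio
in (\ref{eyhat}) has value $-1$ if $i,j,k$ lie in three blocks, that is, if
$u=[ijk]$. Otherwise it has value 0. The second has value $\psi(j)-\psi(m)$,
where
$$\psi(j)=J([ijk],u)-d(F_j,F_i)-d(F_k,F_i).$$
Now $\psi(j)=-1$ if $F_j=F_k$ and $d(F_k,F_i)=2/3$, and otherwise $\psi(j)=0$.
So assume that $d(F_k,F_i)=2/3$. If $u$ is a tripod, we may take $k=a$ and
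$i\in(a,b]$, and then neither $j$ nor $m$ is in the block of $k$. If $u$ is an
arc, then $k=a$ or $i=b$. The block of $k$ contains neither $j$ nor $m$ if
only $k=a$, both if only $i=b$, and just $j$ if $u=\pair{l_i}{v_k}$. This
proves (\ref{eform}).

The cluster variable $y_j$ is pointed. Its Laurent expansion gives
$\deg_{x_i}y_j\le L(g(y_j),e_i)$, and Lemma~\ref{llower} gives
$L(g(y_j),e_i)\le J(y_j,x_i)$. By (\ref{eflat}) both are equalities, so
(\ref{edual}) holds and $Z_g$ is defined. By Lemma~\ref{lcost},
$J(Z_g,X^a)\le L(g,a)$. Lemma~\ref{llower} now shows that each web in $Z_g$
has exponents $g+\sum n_kb_k$ with $n_k\ge0$, and the $n_k$ are integers by
the congruence for costs. One of these webs, $W_g$, contains $X^g$, and so
$J(W_g,X^a)=L(g,a)$.

Finally, let $W$ be any basis web, and let $c\in\supp W$. The numbers
$n_i=J(W,x_i)-L(c,e_i)$ are non-negative integers. They vanish for frozen $i$,
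as one sees by drawing $x_i$ along the boundary. If $g=c-\sum n_kb_k$, then
$J(W,x_i)=J(W_g,x_i)$ for all $i$. A basis web is determined by these numbers
\cite[Thm.~1.1]{SSW}, so $W=W_g$. (The conventions there differ from ours by a
reflection.) The coefficient of $X^g$ in $W_g$ is $\pm1$, since both the web
expansion of $Z_g$ and the Laurent expansion of $W_g$ are integral. This
proves T2, and T3 follows by reflection.
\end{proof}

\begin{proposition} If $T$ is tight, then so is its mutation $T'$ at any
index $k$.
\end{proposition}
\begin{proof} Let $E_\pm$ be the involution of $\Z^N$ that sends $e_k$ to
$-e_k+[\pm b_k]_+$ and fixes the other $e_i$. A monomial in $T'$ is
$$u=X'^a=X^{E_-a}(1+\yh_k)^{a_k},\qquad E_+a=E_-a+a_kb_k.$$
By (\ref{eform}), the form $L'(a,c)=L(E_\pm a,E_\pm c)$ does not depend on the
sign. It satisfies (\ref{eform}) for $T'$, because $E_+b_k'=-b_k$ and
$E_+b_j'=b_j+[(b_k)_j]_+b_k$ for $j\ne k$.

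Let $W$ occur in $u$. Then $J(W,x_i)\le J(u,x_i)$ and $J(x_i,W)\le J(x_i,u)$.
By (\ref{etight}), $\supp W$ lies on the segment from $E_-a$ to $E_+a$. Since
$[W]$ is a Laurent polynomial in $T'$, it is divisible by $(1+\yh_k)^{a_k}$.
Hence $[W]=\pm u$, which is T1.

Now let $W$ be any basis web. Put $g=g(W)$ and $g'=E_\epsilon g$, where
$\epsilon$ is the sign of $g_k$. By (\ref{esym}), (\ref{etight}) and
(\ref{edual}),
$$J(x_j,u)=L(e_j,E_+a),\qquad J(y_j,u)=J(u,x_j)=L(g(y_j),E_-a).$$
In both formulas the choice of $E_\pm$ matters only when $j=k$. Since $W$
occurs in $Z_g$, Lemma~\ref{lcost} gives $J(W,u)\le L'(g',a)$.

On the other hand, Lemma~\ref{llower} applies to $u$ with
$\lambda(c)=L(c,E_+a)$. Grade the Laurent ring of $T$ by $\lambda$. Since
$\lambda(b_k)\ge0$, the variable $x_i'$ has top degree $L'(e_i,a)$, and the
top terms of these variables are algebraically independent. So
$L'(c',a)\le J(W,u)$ for every exponent $c'$ of $W$ in $T'$. As $a$ is
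arbitrary, $[W]$ is $X'^{g'}$ times a polynomial in the $\yh_j'$.

It remains to find the constant term. The terms of $[W]$ that involve no
$\yh_j$ with $j\ne k$ have the same sum in $T$ and in $T'$, say
$\pm X^gG(\yh_k)$ with $G(0)=1$. If $g_k\ge0$, this sum is
$\pm X'^{g'}(1+\yh_k^{-1})^{g_k}G(\yh_k)$. If $g_k<0$, it is
$\pm X'^{g'}(1+\yh_k)^{g_k}G(\yh_k)$. In either case the factor after
$X'^{g'}$ is a polynomial in $\yh_k'=\yh_k^{-1}$. This forces $G=1$ in the
first case and $G=(1+\yh_k)^{-g_k}$ in the second. Thus $W$ is pointed at
$g'$, and $J(W,u)=L'(g',a)$. The map $g\mapsto g'$ is bijective, so T2 holds.
The proof of T3 is symmetric.
\end{proof}

All clusters are therefore tight, and all cluster monomials are basis webs.
Suppose that $[W]=\pm X^a$ and that $D$ is an $m$-fold cover of $W$. Drawing
$D$ close to $W$ gives $J([D],x_i)\le L(ma,e_i)$ and
$J(x_i,[D])\le L(e_i,ma)$. By (\ref{etight}), any exponent $ma+\sum n_kb_k$ of
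$[D]$ has $n_k\ge0$ and $n_k\le0$ for all $k$. Thus (a) implies (c).

\section{State sums on covers} \label{sstate}

Condition (c) passes to the components of a web. In this section and the next,
$W$ is a connected basis web in $R$.

A \emph{dart} is a directed edge that points to a trivalent vertex; its
direction need not be the orientation of the edge. If it also leaves a
trivalent vertex, its \emph{inputs} are the darts that enter that vertex along
the other two edges. We say that the inputs \emph{feed} it. Suppose that each
dart into a sink has a vector and each dart into a source has a covector. An
interior edge $e=ab$ then has a $3\times3$ matrix $M_e$ of pairings between
the darts into $a$ and those into $b$. The \emph{straight} entry pairs the two
darts on $e$. The darts off $e$ give a $2\times2$ block. It has a \emph{side}
entry for each side of $e$, and two \emph{crossed} entries, which pair darts
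on opposite sides.

Let $\Oo=\R[[t]]$, ordered by the sign of the lowest coefficient.

\begin{proposition} There are vectors and covectors $\mu(m)$ over $\R((t))$,
one for each dart, with the following properties.
\begin{description}
\item[F1.] The three darts into a vertex give a basis. Each $\mu(m)$ is
proportional to the cross product of its inputs, and legs at the same marked
point have proportional vectors.
\item[F2.] Straight entries are units of $\Oo$, crossed entries are $t^{-1}$
times units, and side entries lie in $\Oo$.
\item[F3.] A side entry vanishes only if the face on that side is a pinched
square or an interior hexagon. In a hexagon $a_1\cdots a_6$, let $C_j$ pair
the darts that enter $a_j$ and $a_{j+1}$ from outside. If the side entry of
$a_1a_2$ in the hexagon vanishes, then $C_4=0$ and $C_3C_5=0$.
\end{description} \label{pframes}
\end{proposition}
\begin{proof} We first make a model for each interior or pinched face $F$. Let
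$a_1,\ldots,a_r$ be its trivalent vertices, and call the third edge at $a_j$
its \emph{spoke}. Put $2k=r$ if $F$ is interior and $2k=r+3$ if it is pinched.
Represent the vertices and sides of a convex $k$-gon alternately by real
vectors and covectors $z_j$, $j\in\Z/2k$, with a vector when $a_j$ is a sink.
Their pairings are zero for adjacent indices and positive otherwise. Put $z_j$
on the spoke into $a_j$. Put $f_j^+=z_{j-2}$ and $f_j^-=z_{j+2}$ on the darts
that enter $a_j$ going forward and backward around $F$. If $F$ is pinched, its
two legs receive the same vector.

Now choose $C_j\in t\Oo$ for each edge $a_ja_{j+1}$. Correct the covector
spokes, linearly in these parameters, so that $\pair{z_j}{z_{j+1}}=C_j$.
Recompute $f_{j\pm1}^\pm$ as a multiple of $z_j\times f_j^\pm$, normalized by
a fixed linear functional so that it is unchanged modulo $t$. If $F$ is
pinched, we start at the legs. If $F$ is interior, we iterate around it. This
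converges because
\begin{equation}
z_{j+1}\times(z_j\times f)=\pair{z_{j+1}}{f}z_j-C_jf. \label{etwostep}
\end{equation}

In this model the straight and crossed entries are positive units, and the
outer side entry is $C_j$. The inner one is $B_j=\pair{f_j^+}{f_{j+1}^-}$,
which is $\pair{z_{j-2}}{z_{j+3}}$ modulo $t$. It is a positive unit if
$k\ge4$, and it is zero for a pinched square. For an interior hexagon, expand
$f_1^+$ and $f_2^-$ by (\ref{etwostep}). The two mixed terms vanish, leaving
\begin{equation}
B_1=\alpha C_4+\beta C_3C_5 \label{ehex}
\end{equation}
with $\alpha$ and $\beta$ positive units. For a side of an edge in any other
face, we simply take the straight, crossed and inner entries to be 1, and the
outer entry to be a parameter $C$.

Each interior edge $e$ now has two matrices, one from each side, and we
rescale to make them agree. At each corner of each vertex, divide the three
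basis elements of the model by positive units, and divide the spoke also by
$t$. The straight and crossed entries match the three darts into one end of
$e$ with the three into the other, so they define a threefold cover of $W$. At
a vertex of this cover, the ratios of our units in the three corners are
subject only to having product 1. Each interior edge of the cover imposes one
monomial condition on the ratios at its two ends, and the legs impose none. We
solve these conditions along a spanning forest rooted at legs. The solution
consists of Laurent monomials in the straight and crossed entries.

The side entries agree if $C_{e,F'}=t^2\rho B_{e,F}$ for the two sides $F,F'$
of each edge, in either order, where $\rho$ is another such monomial. As
functions of the parameters $C$, the right sides define a $t$-adic contraction
which preserves the condition that all $C\ge0$. So there is a non-negative
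solution.

The matrices $M_e$ now identify the spaces at adjacent vertices. The holonomy
around each interior face is trivial, because its model lives in one space. We
may therefore identify all of the spaces, and F1 and F2 follow. Property F3
follows from (\ref{ehex}), whose terms cannot cancel.
\end{proof}

Consider a closed walk in $W$ that never backtracks. At each end of each step,
one incoming dart is off the walk. Call the walk \emph{admissible} if, at
every step, these two darts have a non-zero pairing.

\begin{proposition} If $W$ satisfies (c), it has no admissible closed walk.
\label{pwalk}
\end{proposition}
\begin{proof} Evaluate a cover $D$ at the vectors on the legs in
Proposition~\ref{pframes}. Expand the determinant at each vertex in the basis
dual to its incoming darts. This writes $[D]$ as a state sum, with a
permutation at each vertex and an entry of $M_e^{-1}$ on each interior edge.
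The permutation at a vertex must fix any legs there. Let $Z(D)$ be the sum
divided by the weight of the state in which all permutations are trivial.

Call an edge \emph{excited} if it does not use the straight entry. By F2, each
excited edge contributes a factor in $t\Oo$. No vertex meets exactly one
excited edge. Hence $Z(D)\equiv1$ modulo $t^s$ if $D$ has girth at least $s$.
Comparing constant terms, condition (c) gives $Z(D)=Z(W)^m$. Covers of large
girth then show that $Z(W)=1$, so that $Z(D)=1$ for all $D$.

Suppose that $\gamma$ is admissible. If it lifts to an embedded cycle in $D$,
exactly one state excites just that cycle. Its weight $w$ is non-zero, by the
formula for the inverse of a $2\times2$ matrix. Let $s$ be the order of $w$ in
$t$. In a cover of very large girth, lift $\gamma$ to a path from one lift of
its first edge to the next, and exchange the heads of these two lifts. The new
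cover $D$ has exactly one cycle of length at most $s$, and it is a lift of
$\gamma$. Thus $Z(D)\equiv1+w$ modulo $t^{s+1}$, a contradiction.
\end{proof}

\section{From covers to forests} \label{sforest}

Call a dart $p$ a \emph{predecessor} of $m$ if $p$ feeds an input of $m$ and
$\mu(p)$ is proportional to $\mu(m)$. If $z$ is the other input of $m$, the
second condition says that $\pair{\mu(p)}{\mu(z)}=0$. By F2, $\mu(m)$ is then
a unit times $t\mu(p)$, so chains of predecessors are finite. Each input is
fed by at most one predecessor. Call two darts \emph{siblings} if they have a
common predecessor or are legs at the same marked point.

\begin{lemma} Let $p$ be a predecessor of $m$, and let $z$ be the input of $m$
that $p$ does not feed. If a predecessor of $m$ feeds $z$, then it is a
sibling of $p$. Otherwise $z$ is a sibling of an input of $p$ which is not fed
by a predecessor of $p$. \label{ldiamond}
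\end{lemma}
\begin{proof} The darts $p$ and $z$ give a vanishing side entry, so F3
applies. In a pinched square, one of them is a leg, and the other is fed by
the second leg. We have the first case if $p$ is the leg, and the second case
if $z$ is.

In a hexagon, let $p$ be $a_6\to a_1$ and let $z$ be $a_3\to a_2$. Then
$C_4=0$. If $C_5=0$, the spoke into $a_5$ is a predecessor of both $p$ and
$a_4\to a_3$, and we have the first case. Suppose that $C_5\ne0$. Then
$C_3=0$, and the spoke into $a_4$ is a predecessor of both $z$ and
$a_5\to a_6$. Since $C_5\ne0$, no predecessor of $p$ feeds $a_5\to a_6$. By F3
the side entry of $a_2a_3$ is non-zero, so no predecessor of $m$ feeds $z$.
\end{proof}

Divide the darts into \emph{classes} by identifying each dart with its
predecessors, and the legs at each marked point with each other. By
Lemma~\ref{ldiamond} and the diamond lemma, all maximal chains of predecessors
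in a class end at the same marked point or at the same dart. In the second
case, the classes of the two inputs of that dart are the \emph{children} of
the class.

\begin{lemma} Let $z$ be an input of $m$. Either $z$ is fed by a predecessor
of $m$, or the class of $z$ is a child of the class of $m$. In both cases, one
of the two classes is a child of the other. \label{lchild}
\end{lemma}
\begin{proof} The first assertion holds by definition if $m$ has no
predecessor, and in general by Lemma~\ref{ldiamond} and induction. If a
predecessor $p$ of $m$ feeds $z$, apply it again to the input $p$ of $z$, and
continue. The process alternates between the two classes and must stop.
\end{proof}

\begin{lemma} If $W$ has no admissible closed walk, then every chain of
children is finite. \label{lfinite}
\end{lemma}
\begin{proof} Call a dart \emph{bad} if its class begins an infinite chain. A
bad dart has a bad input. Indeed, by Lemma~\ref{lchild}, either its class is a
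child of the class of an input, or its two children are the classes of its
inputs.

Let $z$ be a bad input of a bad dart $m$. If a predecessor of $m$ feeds $z$,
let $p$ be that predecessor, which is bad. Otherwise let $p$ be any bad input
of $z$. The other input of $z$ is then not a predecessor of $m$, so the walk
$p,z,m$ satisfies the admissibility condition at $z$. Repeating this, we
extend the walk backward forever, and it contains an admissible closed walk.
\end{proof}

The \emph{core} of a diagram is its largest subgraph in which every vertex has
valence at least 2. Two kinds of arborizing steps will change the core:
\begin{description}
\item[A.] The vertices $a,b,c$ and all three edges at $b$ are in the core.
\item[B.] The vertices $a$ and $b$ are in the core, and $c$ is the root of a
tree hanging from $b$.
\end{description}

\begin{proposition} If $W$ satisfies (c), then it becomes a forest after steps
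of types A and B and steps inside hanging trees. \label{pforest}
\end{proposition}
\begin{proof} We use Hall's free projective plane $\Pi$ \cite{Hall}, generated
by the marked points and four further points. Every point or line of $\Pi$
other than a generator is born as the product (join or meet) of two earlier
elements, its children. Two elements are incident if and only if one is a
child of the other. Each element is incident with infinitely many others.

Call a dart of a diagram \emph{relevant} if it lies in the core or points
toward it. For a relevant dart, define sets $S_h(m)\subset\Pi$ as follows. If
$m$ is a leg, $S_h(m)$ consists of its generator. Otherwise $S_0(m)$ consists
of all points or all lines, as appropriate, and $S_{h+1}(m)$ consists of the
products of two distinct elements taken from the sets $S_h$ of the two inputs.
Say that the diagram \emph{converges} if all of these sets are singletons for
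large $h$.

The web $W$ converges. By Proposition~\ref{pwalk} and Lemma~\ref{lfinite}, we
can recursively assign to each class the product of the elements of its
children. To see that the two factors are distinct, evaluate elements of $\Pi$
by cross products of the vectors on the legs. Inductively, the element of a
class evaluates to a non-zero multiple of $\mu$, because a product is either
born from its two factors or is a child of one of them. By
Lemma~\ref{lchild}, the element of $m$ is the product of those of its inputs,
so it lies in every $S_h(m)$. Now induct on the class, and within a class on
predecessors. By the first part of Lemma~\ref{lchild}, for large $h$ every
possible value of either input is incident with the element of $m$. So that
element is the only possible product.

An arborizing step preserves convergence. In the notation of (\ref{earb}), the
old value leaving $b$ along $y$ is a product of two elements incident with
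$\tau$, so it is $\tau$. If the dart leaving along $x$ is relevant, its old
value is $\tau\cdot((\tau\cdot z)\cdot y)$. Since this is defined, the
limiting value of $y$ is not incident with $\tau$. With that value of $y$, the
expression equals the new value $\tau\cdot z$ for every $z\ne\tau$. The dart
leaving along $z$ is similar. Thus the new sets contain the old limits and
eventually lie in the old sets.

It remains to show that a convergent diagram with a non-empty core admits one
of the listed steps. Suppose that it does not. Each hanging tree then spells
out the birth of its element of $\Pi$, since otherwise it would contain a
step. The core has no double edge: the other two inputs at its ends could not
be incident, and then every element incident with one of them would be
reproduced on going around the double edge.

Consider a dart that leaves a core vertex along the core. We claim that if a
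tree $\tau$ hangs from that vertex, then $S_h$ contains all but finitely many
elements incident with $\tau$. If no tree hangs there, then $S_h$ contains all
elements of its type outside finitely many pencils. This follows by induction
on $h$, with two possible exceptions. The first is a vertex whose two inputs
are confined to the same pencil. The second is a pair of adjacent vertices
whose trees are incident. These give steps of types A and B respectively, so
they do not occur. The claim contradicts convergence.
\end{proof}

In particular, (c) implies (b).

\section{Planar ruler constructions} \label{splans}

A \emph{label} is a vector or covector obtained from $v_1,\ldots,v_n$ by cross
products, taken up to sign. Two labels are \emph{incident} if they pair to
zero. If $m$ and $m'$ are incident with $c\ne0$, define a rational invariant
by $m\times m'=(m,m')_c\,c$. For a chain $a,b,c,d$ of incident labels,
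\begin{equation}
\pair{a}{d}=\pm(a,c)_b\,(b,d)_c. \label{echain}
\end{equation}

\subsection{Plans}

A \emph{room} is a disk whose boundary is divided into arcs called
\emph{doors}, together with a connected bipartite plane graph. The nodes of
the graph carry labels, and adjacent nodes carry incident labels. Each door
belongs to a node. In cyclic order, the doors trace a walk once around the
outside of the graph, except that the walk may go back and forth along an edge
instead of traversing it once. The nodes just before and after a door are its
\emph{ends}, and the door is \emph{proper} if they are different.

A \emph{plan} is a set of rooms in which some doors are glued in pairs. Glued
doors are \emph{partners}; they have the same label and the same labels at
their ends. The other doors are \emph{free}. The initial plan has one room.
Its graph is the cycle $v_1,v_1\times v_2,v_2,\ldots,v_n\times v_1$, with one
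free door at each node. All other plans are obtained by two operations.

\begin{description}
\item[Collar.] Glue a free door at $c$ to a new room. Its graph is a node $c$
with copies of the ends of the door as leaves, and it has one door for each
angle. We do this silently whenever a door needs a partner.
\item[Cut.] Take doors $d,d'$ of one room at distinct nodes $c,c'$, which are
either adjacent or of the same type. If they are at distance 1 or 2, let $\pi$
be the shortest path between them and call the cut \emph{short}. Otherwise let
$\pi$ be a new path $c,\,c\times c',\,c'$ and call the cut \emph{long}. Divide
the room along an arc from $d$ to $d'$, and close each half of the walk with
$\pi$. The graph of each new room is the part that its walk traverses. If
$\pi$ has a middle node, each new room has a free door there.

The door $d$ is now in two pieces, and we divide its partner likewise. Let $e$
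be the node after $c$ on $\pi$. Between the two pieces of the partner, insert
a free door labelled $e$. It belongs to the corresponding end if $e$ is an end
of $d$, and otherwise to a new leaf. Do the same at $d'$.
\end{description}

Thus a cut draws the line through two points, or the point on two lines, and
makes it available beyond both doors.

Glued doors connect the nodes of different rooms into \emph{wires}. A node of
degree at least 2 determines a polygon, possibly a bigon, whose vertices are
its neighbors. Its sides are the proper doors of the node and, if the node is
on a cycle, its inner angle. In each wire we glue these polygons along the
proper doors, and we call the result a \emph{pencil}.

\begin{lemma} Each wire is a tree, and its nodes of degree at least 2 are
connected by proper doors. Hence each pencil is a polygon. The graph of a room
is either a cycle of length at least 6 with leaves attached, or a tree of
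diameter at most 4. If the diameter is 4, with inner path $p,l,p'$, then $pp'$
is a free side of the pencil of $l$. \label{lshape}
\end{lemma}
\begin{proof} We induct on the operations, and we declare each node \emph{fat}
or \emph{thin} so that two further conditions hold. Call a room \emph{small}
if it has at most two fat nodes.
\begin{description}
\item[1.] In any other room the fat nodes form a cycle of length at least 6,
or a path $p,l,p'$. In the second case, $pp'$ is a free side of the pencil of
$l$, and only small rooms lie between it and this node.
\item[2.] A wire with a node of degree at least 2 is entirely fat. Any other
wire either has exactly one thin node, in a room that is not small, or is
entirely thin and lies in small rooms.
\end{description}
These conditions imply the assertions about rooms.

Consider the wire of $c$ in a cut. Suppose first that $e$ is not an end of
$d$. Then both pieces of $d$ are proper, and they join the two copies of $c$
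through the partner. Moreover, $c$ has degree at least 2, or else the cut is
long and $c$ is the only thin node of its wire. So the node that receives the
new leaf is fat, and it had degree 1 if $d$ was improper. In particular, its
walk still goes once around its graph. Suppose instead that $e$ is an end of
$d$. Then the copy of $c$ in one half has degree 1, and the other copy keeps
all of the proper doors. In both cases the wire remains a tree of the required
kind. Any node other than $c$ and $c'$ that appears in both halves divides its
wire into two such trees.

Copies of a node inherit its status, new leaves are thin, and the center of a
collar is fat. We then make four adjustments. First, all nodes of degree at
least 2 become fat. Second, if a wire has been divided and one part has
neither a thin node nor a node of degree at least 2, then the new copy in that
part becomes thin. After a long cut, the fat nodes of the halves now form the
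two new cycles. After a short cut, each node off $\pi$ has at most one fat
copy.

Third, consider a short cut in a room that is not small. If some half has no
fat node off $\pi$, choose such a half and make all of $\pi$ fat in it. It
satisfies condition 1 because of its new free door, and the other half keeps
the old fat nodes. There is always such a half if the graph has a cycle,
namely the half whose walk does not go around the cycle. If there is none,
then the cut separates $p$ from $p'$, and both halves are small.

Fourth, as long as a thin node in a small room has fat nodes in its wire, make
them thin. They have degree 1, so their rooms become small. This restores
condition 2. Small rooms stay small and admit only short cuts, and a short cut
that divides a pencil leaves a free side on both parts. So the free side in
condition 1 persists.
\end{proof}

The next lemma is where the planarity of the construction is used. We regard
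labels as functions of a point $u\in V^n$. Where they are non-zero, each
pencil gives a configuration in a projective line, and each cycle gives a
polygon in a projective plane.

\begin{lemma} Suppose that at $u_0$ no label vanishes and every side of every
pencil has distinct ends. Deform the configurations of the pencils and the
cycles continuously and independently. Assume that the sides of the pencils
keep distinct ends, and that consecutive triples in the cycles stay in general
position. Then there is a path $u_t$ along which no label vanishes and which
induces these deformations up to projective equivalence. \label{lmove}
\end{lemma}
\begin{proof} A \emph{realization} of a plan assigns points and lines to the
nodes of each room, in a projective plane of its own, with adjacent nodes
incident. It also assigns to each glued pair of doors a projective isomorphism
between the sets of elements incident with their nodes, which matches their
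ends. We require that every free proper door have distinct ends.

The deformation gives a path of realizations. For a node on a cycle, identify
its set of incident elements with the line of its pencil by matching the two
ends of its inner angle; this places the leaves. Place the nodes of a tree one
at a time. The isomorphisms at proper doors come from the pencils, and those
at improper doors need only match one element. All choices can be made
continuously.

We show by induction that any path of realizations that starts at $u_0$ comes
from a path $u_t$, with all of the isomorphisms equal to the identity. This is
clear for the initial plan, and a collar changes nothing.

Consider a cut. Through the partners, we have isomorphisms between the two
halves at $c$ and at $c'$, and they respect $\pi$. They are induced by a
single projective transformation. If $\pi$ has a middle node, then $c\ne c'$
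because of the free doors. With the middle node at infinity, the
transformation is $(x,y)\mapsto(ax+b,a'y+b')$, or the dual of this. If $\pi$
is an edge, we use that the stabilizer of a flag maps onto the product of the
two affine groups. We choose the transformation continuously and apply it to
one half.

The two copies of each node now coincide. This is clear for the nodes of $\pi$
and for the ends of $d$ and $d'$. The only other shared node occurs for a long
cut in a tree. It is the middle node $l$ of the inner path $p,l,p'$, and it is
determined by $p$ and $p'$, which are distinct by Lemma~\ref{lshape}. We thus
have a path of realizations of the previous plan, and it comes from some
$u_t$. The new label $c\times c'$, if there is one, does not vanish.
\end{proof}

\subsection{Seeds of a plan}

A \emph{seed} of a plan consists of a triangulation of each pencil and, for
each cycle with $k$ vectors, a cluster of $\Gr(3,k)$. Its \emph{values} are
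the $(m,m')_c$ for the sides and diagonals of the triangulations, and the
variables of the clusters evaluated on the vectors of the cycles. The frozen
ones among these variables are monomials in the values of inner angles. Using
the covectors of a cycle instead gives the same values up to such monomials,
because the twist takes clusters to clusters up to frozen factors \cite{MS}.

The \emph{content} of a label is the greatest common divisor of its
coordinates. Call a seed \emph{good} if its labels and values are non-zero,
and if there is a cluster $T$ of $R$ such that, modulo scalars,
\begin{description}
\item[1.] the values generate the group of Laurent monomials in $T$, and
\item[2.] the content of every label is a monomial in $T$.
\end{description}

\begin{lemma} If one seed of a plan is good, then all are. \label{lgood}
\end{lemma}
\begin{proof} It suffices to consider one flip in a pencil or one mutation in
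a cycle. It replaces a value $\xi$ by $\xi'$, where $\xi\xi'=M_1+M_2$ and the
$M_i$ are signed monomials in the remaining, \emph{shared} values. Let $T$ be
the cluster of the good seed, and let $U\subset V^n$ be the set where no
variable of $T$ vanishes. If $\xi'$ has no zero in $U$, then $M_1$ and $M_2$
are proportional, and the new seed is good with the same $T$.

Otherwise let $u_0$ be a generic point of any component of the zero set of
$\xi'$ in $U$. By condition 2, no label vanishes there. By the Laurent
phenomenon for two adjacent clusters, the Pl\"ucker coordinates of the pencil
or cycle in question are polynomials in $\xi$, $\xi'$ and the shared values
and their inverses. So we can deform it, with its shared values fixed, by
moving $(\xi,\xi')$ along the axes from $(\xi(u_0),0)$ to $(0,1)$.
Lemma~\ref{lmove} gives a path from $u_0$ to a point $u_1$. Along this path,
no label or shared value vanishes, and $M_1+M_2=0$. At the end,
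$\xi(u_1)=0$ and $\xi'(u_1)\ne0$. In particular, $\xi'$ is not identically
zero.

The variables of $T$ are distinct primes in $\C[V^n]$. So a Laurent monomial
that is regular and non-zero at a point involves no variable that vanishes
there. Some variable $x_k$ vanishes at $u_1$, and the shared values do not
involve it. By condition 1, they generate all Laurent monomials in the other
variables, and $\xi$ is $x_k$ times such a monomial. Hence the other variables
do not vanish on the path. The variable $x_k$ is mutable, because the doors of
the initial room survive as free sides of pencils.

Since $\xi'$ is regular at $u_1$, the binomial $M_1+M_2$ vanishes on the
divisor $x_k=0$. The other variables map this divisor dominantly to the locus
$\yh_k=-1$. Therefore $-M_1/M_2=(-\yh_k)^j$ for some $j\ne0$. It follows that
$\yh_k$ is constant along the path, so $\yh_k(u_0)=-1$. As $u_0$ was taken in
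any component, $j=\pm1$. Thus $\xi'$ is $x_k'$ times a Laurent monomial in the
other variables. No content is divisible by $x_k$, since no label vanishes at
$u_1$. The new seed is therefore good for the mutation of $T$ at $k$.
\end{proof}

\begin{theorem} Every seed of every plan is good. \label{thplan}
\end{theorem}
\begin{proof} The initial plan has good seeds. Goodness depends only on the
labels, pencils and cycles, and by Lemma~\ref{lgood} we may use any convenient
seed before and after each operation.

A collar, or a short cut along an edge, does not change the pencils or cycles.
A short cut along $c,l,c'$ divides the pencil of $l$ along the chord $cc'$,
and we use a triangulation that contains this chord.

A long cut in a tree joins the ends of a path $c,p,l,p',c'$. It divides the
pencils of $p$, $l$ and $p'$ along the chords $cl$, $pp'$ and $lc'$, which we
include in the seed. It also makes two hexagons that contain $q=c\times c'$.
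The new values of sides are $(c,c')_q=1$, $(p,q)_c=\pm\pair{p}{c'}$ and
$(p',q)_{c'}=\pm\pair{p'}{c}$. By (\ref{echain}) they are monomials in the old
values, and the content of $q$ divides $\pair{l}{q}=\pm(p,q)_c\,(l,c)_p$.

For a long cut in a room with a cycle, we show that the plan has good seeds
before the cut if and only if it has them afterward. By duality, assume that
$c$ and $c'$ are vectors. Regard the cycle as a polygon with vertices
$p_1,\ldots,p_k$ and sides $l_{12},\ldots,l_{k1}$, and regard the vector
leaves as points on its sides. The cut is a chord of this polygon. It adds a
triangle to the pencil of each vertex at which it ends. If it ends at a point
$q$ on a side $pp'$, it removes the triangle $pqp'$ from the pencil of that
side.

First suppose that the chord is $p_1p_j$. Use the cluster that consists of the
frozen variables and the $[p_1p_ap_b]$, where $ab$ runs over the edges of a
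triangulation of the polygon $2,\ldots,k$ that contains the triangle $2,j,k$.
It restricts to clusters of both halves. Keep the old inner angles at $p_1$
and $p_j$ as diagonals. The new inner angles have the value 1 or values such
as $[p_1p_2p_j]/(p_1,p_2)_{l_{12}}$. So the two seeds generate the same group,
and the content of $p_1\times p_j$ divides $[p_1p_2p_j]$.

Next suppose that $k=3$ and that the chord $l=p_2\times q$ ends at a point $q$
on $l_{31}$. Use an old seed that contains the triangle $p_3qp_1$. Up to sign,
the new values of sides other than 1 are
$$(l_{31},l)_q=\pair{l_{31}}{p_2},\quad
(l_{12},l)_{p_2}=\pair{l_{12}}{q},\quad (l_{23},l)_{p_2}=\pair{l_{23}}{q}.$$
The only one that is lost is
$(p_1,p_3)_{l_{31}}=\pm\pair{l_{12}}{p_3}/(l_{12},l_{31})_{p_1}$. By
(\ref{echain}), the two seeds again generate the same group. The content of
$l$ divides $\pair{l}{p_1}$, which lies in this group.

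The remaining cases reduce to these two, because the pencils and cycles
produced by non-crossing chords do not depend on the order of the cuts. For a
chord from a vertex $p$ to a point $q$ on a side, first cut from $p$ to the
two ends of that side, and then along $pq$. We reach the same pencils and
cycles by cutting along $pq$ first and then between vertices. For a chord
between points $q$ and $q'$ on two sides, first cut from $q$ to the two ends
of the side of $q'$, and argue in the same way. In both arguments we omit any
auxiliary chord that runs along a side.
\end{proof}

Two consequences will be needed. A free proper door survives as a free side of
a pencil in every later plan, with the same value. Call a Laurent monomial in
such values, contents and scalars \emph{permanent}. By Theorem~\ref{thplan}, a
permanent function is a Laurent monomial in the cluster of every seed of every
later plan.

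Second, let $c$ and $l$ be non-adjacent nodes of opposite type in one room,
and let $p$ be an end of a door at $l$. Cut from $c$ to $p$, with middle node
$l'$, and then from $l'$ to $l$. By (\ref{echain}),
\begin{equation}
\pair{l}{c}=\pm(c,p)_{l'}\,(l',l)_p \label{eoutput}
\end{equation}
is now permanent, and in particular non-zero. So two nodes of a room that have
incident labels are adjacent.

\section{From forests to clusters} \label{sreach}

\begin{proposition} If $W$ satisfies (c), then $\pm[W]$ is a cluster monomial.
\end{proposition}
\begin{proof} We carry out the steps of Proposition~\ref{pforest}, for all
components of $W$, in a plan that grows as we go. We maintain a diagram with
labelled legs, drawn without crossings in the union of the rooms, whose
invariant is $[W]$ up to a permanent factor. Each leg starts on a door with
its label. A trivalent vertex lies inside a room. A vertex together with a leg
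labelled $c$ may instead be drawn as a \emph{$c$-segment}. This is a piece of
the strand formed by its other two edges, which crosses at least one door and
crosses only doors labelled $c$. Nothing else crosses a door. We begin with
$W$ drawn in the initial room.

The basic operation is to cut along an arc of the drawing that joins two doors
of a room, and to erase that arc. If the strand continued through one of these
doors, it now starts on the new door in the partner.

We first explain how to evaluate hanging trees. If a leg labelled $c$ ends at
a trivalent vertex, shrink the leg and push the other two edges slightly
through its door. This makes a $c$-segment. If a leg labelled $u$ runs into a
$c$-segment, then $u\times c\ne0$, because $[W]\ne0$. Cut along the arc from
the start of the leg to the first door of the segment. The strand now starts
on a door with a label $l$, where $u\times c=(u,c)_l\,l$ and the scalar is
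permanent. If it goes on to cross another door of the segment, cut again. The
labels $l$ and $c$ are incident, so this is a short cut along an edge, and it
passes $l$ through that door. In the end we have a leg labelled $l$.

These operations reduce the drawing to the core, with a segment in place of
each vertex that has a hanging tree. The label of the segment is proportional
to the value of the tree. Each component without a cycle becomes a single arc
in a room. An arborizing step inside a hanging tree does not change the
drawing.

In a step of type A, a trivalent vertex $b$ has two edges that lead to
segments with proportional labels. Proportional labels differ by a ratio of
contents, which is permanent, so we treat them as the same label $c$. Join the
two segments and the two edges into one $c$-segment. Detach the third edge
from $b$, and extend it alongside this segment until it reaches a door. It
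becomes a leg labelled $c$, as (\ref{earb}) requires.

In a step of type B, an edge joins a $c$-segment to an $l$-segment, where $c$
and $l$ are incident. Cut along the arc between the last door of the one and
the first door of the other. This passes $l$ into the $c$-segment and $c$ into
the $l$-segment. Pass them through the remaining doors as before. We obtain
two legs, in agreement with
$\pair{c\times x}{l\times y}=-\pair{c}{y}\pair{x}{l}$.

When the core is gone, the drawing consists of disjoint arcs. Each joins a
door with a vector label $c$ to a door with a covector label $l$, and $[W]$ is
a permanent multiple of the product of the pairings $\pair{l}{c}$. Choose an
arc that is nearest to an end $p$ of its covector door. The two cuts that give
(\ref{eoutput}) can be drawn alongside this arc, away from the others. They
make its pairing permanent, and we erase the arc.

After all arcs are erased, $[W]$ itself is permanent. By
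Theorem~\ref{thplan} it is a scalar times a Laurent monomial in a cluster of
$R$. The exponents are non-negative because $[W]$ is a polynomial. The scalar
is $\pm1$ because cluster monomials are basis webs.
\end{proof}

This completes the equivalences in Theorem~\ref{thmain}. For its last
sentence, note that the factors of a cluster monomial are again webs, so an
indecomposable one is a cluster variable. Conversely, a cluster variable is
irreducible, so its forest has only one component.

\section{What remains?}

Hernandez and Leclerc \cite{HL} conjecture that a dual canonical vector whose
square is dual canonical is a cluster monomial. For $\Gr(3,n)$,
Theorem~\ref{thmain} removes mutations from this conjecture: it now says that
such a vector is an arborizable web. We have not proved this. A proof would
need to turn the closed walks of Section~\ref{sstate} into extra terms in the
square, much as closed flow lines give the extra terms in \cite{KK}.

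Fomin and Pylyavskyy also state their conjectures for invariants of vectors
and covectors together. Section~\ref{stight} applies to the ring $A$, but our
proof of the equivalences is written only for $R$. In higher rank, both the
basis webs of Section~\ref{stight} and the planar convexity of
Section~\ref{sstate} would need substitutes.

\begin{thebibliography}{99}

\bibitem{CZ} R. Casals and E. Zaslow, Legendrian weaves: $N$-graph calculus,
flag moduli and applications, \emph{Geom. Topol.} 26 (2022).

\bibitem{CC} M. Chertkov and V. Chernyak, Loop series for discrete statistical
models on graphs, \emph{J. Stat. Mech.} (2006).

\bibitem{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, Quivers with potentials
and their representations II, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{FG} V. Fock and A. Goncharov, Moduli spaces of local systems and
higher Teichm\"uller theory, \emph{Publ. Math. IH\'ES} 103 (2006).

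\bibitem{FP} S. Fomin and P. Pylyavskyy, Tensor diagrams and cluster algebras,
\emph{Adv. Math.} 300 (2016).

\bibitem{FZ} S. Fomin and A. Zelevinsky, Cluster algebras IV: Coefficients,
\emph{Compos. Math.} 143 (2007).

\bibitem{Fraser} C. Fraser, Braid group symmetries of Grassmannian cluster
algebras, \emph{Selecta Math.} 26 (2020).

\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, Spectral networks,
\emph{Ann. Henri Poincar\'e} 14 (2013).

\bibitem{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, Factorial cluster
algebras, \emph{Doc. Math.} 18 (2013).

\bibitem{Hall} M. Hall, Projective planes, \emph{Trans. Amer. Math. Soc.} 54
(1943).

\bibitem{HL} D. Hernandez and B. Leclerc, Cluster algebras and quantum affine
algebras, \emph{Duke Math. J.} 154 (2010).

\bibitem{IY} T. Ishibashi and W. Yuasa, Skein and cluster algebras of
unpunctured surfaces for $\mathfrak{sl}_3$, \emph{Math. Z.} 303 (2023).

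\bibitem{KKKO} S.-J. Kang, M. Kashiwara, M. Kim and S. Oh, Monoidal
categorification of cluster algebras, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{KK} M. Khovanov and G. Kuperberg, Web bases for
$\operatorname{sl}(3)$ are not dual canonical, \emph{Pacific J. Math.} 188
(1999).

\bibitem{Kup} G. Kuperberg, Spiders for rank 2 Lie algebras, \emph{Comm. Math.
Phys.} 180 (1996).

\bibitem{MS} B. R. Marsh and J. Scott, Twists of Pl\"ucker coordinates as
dimer partition functions, \emph{Comm. Math. Phys.} 341 (2016).

\bibitem{Neitzke} A. Neitzke, Integral iterations for harmonic maps,
arXiv:1704.01522.

\bibitem{Qin} F. Qin, Triangular bases in quantum cluster algebras and
monoidal categorification conjectures, \emph{Duke Math. J.} 166 (2017).

\bibitem{Scott} J. Scott, Grassmannians and cluster algebras, \emph{Proc.
London Math. Soc.} 92 (2006).

\bibitem{SSW} L. Shen, Z. Sun and D. Weng, Intersections of dual
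$\SL_3$-webs, arXiv:2311.15466.

\end{thebibliography}

\end{document}
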